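\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\cM{\mathcal{M}}\def\cW{\mathcal{W}}\def\cF{\mathcal{F}}

\begin{document}
\title{The Hoffman--Meeks conjecture in genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete, embedded minimal surface in $\R^3$ with finite total curvature and genus one has exactly three ends. By a theorem of Costa, the Costa--Hoffman--Meeks tori are therefore the only such surfaces. The proof deforms a complementary domain of the surface through flat three-manifolds with translational holonomy, and finds a plane of symmetry by continuation from a chain of catenoids.
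\end{abstract}

\section{Introduction.}

A central problem of classical minimal surface theory is to determine the topology of the complete, connected, embedded minimal surfaces of finite total curvature in $\R^3$. Schoen~\cite{sc} proved that the catenoid is the only one with two ends. L\'opez and Ros~\cite{lr} proved that the plane and the catenoid are the only ones of genus zero. Costa~\cite{co} proved that those with genus one and three ends are, up to similarity, the members of the one-parameter family of Costa--Hoffman--Meeks tori. The expected general restriction is the following; see Hoffman and Karcher~\cite{hk}.

\begin{conjecture}[Hoffman--Meeks]\label{conj}
A complete, connected, embedded minimal surface in $\R^3$ with finite total curvature and genus $k$ has at most $k+2$ ends.
\end{conjecture}

One purpose of the structure theorems of Meeks, P\'erez and Ros~\cite{mprS} for singular minimal laminations was to approach this conjecture. They lead to a bound for the number of ends in terms of the genus~\cite{mprB}. That bound comes from a compactness argument and is not explicit. To our knowledge, the conjecture has not been established for any positive genus. Here we prove it in genus one, with no assumption of symmetry.

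\begin{theorem}\label{main}
A complete, connected, embedded minimal surface in $\R^3$ with finite total curvature and genus one has exactly three ends. Consequently, it is a Costa--Hoffman--Meeks torus.
\end{theorem}

Embedded surfaces have too few deformations for a continuity argument. We gain room by keeping only one side of the surface and allowing it to have periods.

\begin{definition}
A {\it flat domain} is a complete, connected, flat three-manifold $\Omega$ with nonempty, smooth, minimal boundary and a parallel orthonormal frame. The frame defines a closed $\R^3$-valued one-form $dX$, whose local primitives $X$ are isometries into $\R^3$. A {\it filled surface} is a connected, nonflat surface $M$ of finite total curvature that is the boundary of a flat domain.
\end{definition}

On a filled torus there is essentially one handle cycle that bounds in $\Omega$. We use its flux and the logarithmic growths of the ends as parameters. These parameters are invariant under reflection in a vertical plane. We show that the surface itself is invariant, and we determine how its ends are distributed on the fixed curves (Theorem~\ref{sym}). With four or more ends, these curves cannot be drawn in a plane without crossing. In higher genus the parameters have no such invariance, and we make no claim about Conjecture~\ref{conj} there.

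Theorem~\ref{main} has the following consequences.
\begin{enumerate}[(I)]
\item A complete, connected, embedded minimal surface in $\R^3$ of genus one, with finite topology and more than one end, is a Costa--Hoffman--Meeks torus. Indeed, it is proper by Colding and Minicozzi~\cite{cm}, and so has finite total curvature by Collin~\cite{col}.
\item Conjecture~\ref{conj} holds for all surfaces with at most four ends.
\item When the genus bound in the convergence theorem~\cite[Theorem 5.1]{mprS} is one, the limits of finite total curvature are catenoids or Costa--Hoffman--Meeks tori.
\end{enumerate}

Several of our tools are borrowed. Continuation in the flux, with openness coming from holomorphy, is the method used by Meeks, P\'erez and Ros~\cite{mprR} for the Riemann examples. Minimal surfaces that bound immersed domains were studied by Cos\'\i n and Ros~\cite{cr}. Corollary~\ref{LR} adapts the deformation argument of~\cite{lr,pr}. Degenerations of embedded surfaces and the forces between their necks are treated by Ros~\cite{ros} and Traizet~\cite{tr}. Our final step uses the principle that real solutions of different combinatorial types cannot collide, which we learned from Eremenko and Gabrielov~\cite{eg}.

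Section~\ref{s2} describes the ends of filled surfaces, and Section~\ref{s3} describes their limits. In Section~\ref{s4} we prove a compactness theorem in genus one. Section~\ref{s5} analyzes the surfaces close to a chain of catenoids, and Section~\ref{s6} contains the proof of Theorem~\ref{main}.

\section{Preliminaries.}\label{s2}

Let $M=\partial\Omega$ be a filled surface with inner unit normal $N$. By the theorems of Huber and Osserman, $M$ is conformally a closed Riemann surface $\Sigma$ minus finitely many ends, and $dX=\mathrm{Re}\,\Phi$ on $M$, where
\[
\Phi=\left(\tfrac12(s_2^2-s_1^2),\ \tfrac i2(s_2^2+s_1^2),\ s_1s_2\right).
\]
Here $s_1,s_2$ are meromorphic spinors, and $g=s_1/s_2$ is the stereographic projection of $N$. The real and imaginary parts of $\int_\gamma\Phi$ are the {\it period} and the {\it flux} of a cycle $\gamma$. Both are vertical exactly when $\int_\gamma s_1^2=\int_\gamma s_2^2=0$.

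An end has {\it order} $k$ if $\Phi$ has a pole of order $k+1$ there. It is {\it cylindrical} if $k=0$, and then its period is nonzero. It is {\it conical} if $k\geq1$. An end of order one without period is planar or catenoidal. Its {\it charge} is its logarithmic growth in the direction of the limit of $N$.

We will often use the following {\it sweeping principle}. Suppose that a Euclidean region is swept out by a continuous family of compact surfaces whose mean curvature vectors point strictly in the direction of motion. Suppose that the first surface is placed in $\Omega$, and that the edges stay fixed or slide along $\partial\Omega$. Then the whole region can be placed in $\Omega$, because a first interior contact with $\partial\Omega$ would violate the maximum principle.

The next lemma is a version of the halfspace theorems of Hoffman and Meeks~\cite{hm}.

\begin{lemma}\label{half}
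Let $\Omega$ be a flat domain with a nonflat boundary component. Then $\Omega$ contains no complete totally geodesic surface, $\partial\Omega$ is connected, and $H_1(\partial\Omega)\to H_1(\Omega)$ is onto.
\end{lemma}
\begin{proof}
Suppose that $\R^2\to\Omega$ is a totally geodesic isometric immersion. Its image lies in the boundary or in the interior. Fix a unit normal pointing into $\Omega$, and let $v(x)\in(0,\infty]$ be the first time at which the normal ray from $x$ meets $\partial\Omega$. This function is lower semicontinuous.

If $v$ is not constant, we may assume that $v>\inf v+\varepsilon$ on a disk $\{|x|\leq a\}$. For $0<s<a$ put $h_s=\inf v+\varepsilon-s\,\mathrm{arccosh}(|x|/s)$. If $h_s-v$ had a positive maximum on $\{|x|\geq a\}$, the set of maximum points would be compact, and also open by the maximum principle. Thus $v\geq h_s$, and letting $s\to0$ gives a contradiction. So $v$ is constant, on each side of the plane. It follows that $\Omega$ is covered by a halfspace or a slab, contrary to hypothesis.

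If $\partial\Omega$ is disconnected, exhaust one component by compact domains and minimize area in $\Omega$ in their homology classes, with fixed boundary. The minimizers meet a fixed arc that joins two boundary components. As in~\cite{hm}, they subconverge to a complete, two-sided, stable minimal surface. This surface is totally geodesic~\cite{fs}, which is impossible. Applying this to the universal cover of $\Omega$ proves the last statement.
\end{proof}

\begin{lemma}\label{ends}
Each conical end $E$ of a filled surface is of one of two kinds.
\begin{enumerate}[1.]
\item $E$ is {\rm free}: it has order one, no period and positive charge, and $\Omega$ contains the Euclidean region that lies on the inner side of $E$ and outside a ball. In particular, large planar sections of $E$ bound flat disks in $\Omega$, which we call {\rm caps}.
\item $E$ is {\rm paired} with an end of the same order and opposite limit normal: outside a compact set, the two ends are joined by a layer of parallel segments in $\Omega$.
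\end{enumerate}
If all ends are conical, then $\Omega$ is the union of these regions and a compact set.
\end{lemma}
\begin{proof}
Take a generic unit vector $e$ near the limit normal of $E$. Then $e$ is not tangent to $M$ at any end, and is not parallel to a line in $M$ or to a nonzero period. Choose a compact domain $D\subset M$ that contains $\{N\cdot e=0\}$ and outside which $N$ is almost constant on each end. For $x\in E$, let $\pi(x)$ be the first point where the ray from $x$ in direction $e$ meets $M$, if there is one.

The map $\pi$ is injective, and its inverse locally preserves the projection along $e$. Hence $\pi^{-1}(D)$ has finite area, and $B=\pi^{-1}(\partial D\cup\{N\cdot e=0\})$ has finite length. So most large circles around $E$, and most radial curves running from them to infinity, avoid $B$. On the connected union of these curves, $\pi$ is either continuous or nowhere defined.

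Suppose that $\pi$ is continuous there. By the area bound, it takes values in one end $E'$. This end is parallel to $E$, since otherwise the length of the segments would decrease to zero along a radial curve. The images of the large circles cannot bound disks in $E'$, because these disks would exhaust an entire graph. Hence they go around $E'$. Comparing turning numbers shows that $E'$ has the same order as $E$. Shrinking the cylinders over the circles sweeps out the layer between the two ends.

Suppose instead that $\pi$ is nowhere defined on these curves. The rays from $E$ are disjoint and compact sets have finite volume, so almost every infinite ray diverges. Choose one of our circles, $c$, with such a ray. The distance to $M$ tends to infinity along the ray. Otherwise $\Omega$ would look, around distant points of the ray, like a halfspace or slab not parallel to $e$. Thus the embedded half-cylinder over $c$ passes through arbitrarily large flat balls. This forces the projection of $c$ along $e$ to be a simple closed curve, so $E$ has order one and no period.

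Close the half-cylinder by a disk in one of these balls and shrink the resulting convex surface. As $c$ is arbitrarily large, this sweeps out the region in item~1. If the charge were not positive, that region would contain a plane, contrary to Lemma~\ref{half}.

Finally, balls in $\Omega$ that touch a given compact part of $M$ have bounded radius, by the maximum principle. Considering nearest boundary points gives the last statement.
\end{proof}

We call a filled surface {\it standard} if all its ends are horizontal, of order one and without periods. For such a surface, let $K$ be the kernel of $H_1(M;\Z)\to H_1(\Omega;\R)$. Let $\Lambda\subset K$ be generated by the loops around the free ends and by the sums of the two loops around each pair of ends.

\begin{lemma}\label{open}
Let $M$ be a standard filled surface.
\begin{enumerate}[1.]
\item A combination of end loops lies in $K$ only if it lies in $\Lambda$. The rank of $K/\Lambda$ is the genus of $M$.
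\item Consider nearby Weierstrass data whose ends are horizontal, of order one and without periods. Suppose that the periods vanish on $K$, and that the two charges of each pair have nonpositive sum. Then these data define a filled surface with the same $K$ and the same pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $M$ has genus $k$, $r$ ends and $m$ pairs. Truncate $\Omega$ by caps and by $m$ annuli across the layers. The result is a compact manifold whose boundary has genus $k+m$. The cycles of this boundary that vanish in $H_1(\Omega;\R)$ form a Lagrangian subspace. By Lemma~\ref{half}, $b_1(\Omega)=k+m$, and for each annulus there is such a cycle that crosses it once and misses the other annuli. This proves the first claim. The second follows because $K$ has rank $k+r-1-m$ and $\Lambda$ has rank $r-1-m$.

For item~2, the change in $dX$ has no periods on $K$. It therefore extends to a small closed form on the truncated domain, and this defines the new flat structure there. The regions at the free ends clearly persist. The thickness of a layer at radius $\rho$ is $c\log\rho+d+O(1/\rho)$, where $-c$ is the sum of the charges. On $M$ we have $c>0$, or else $c=0$ and $d>0$ by the maximum principle at infinity~\cite{lro}. So the thickness stays positive for nearby data with $c\geq0$.
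\end{proof}

\section{Limits of filled surfaces.}\label{s3}

Let $M_n=\partial\Omega_n$ be standard filled surfaces with fixed genus and number of ends. We pass to subsequences freely. Mark on $\Sigma_n$ the ends and the zeros of the three components of $\Phi_n$, and take the limiting stable nodal curve. Each component $Y$ of this curve has a {\it scale} $\lambda_Y>0$, depending on $n$, such that $\Phi_n/\lambda_Y$ converges on $Y$ to a nonzero meromorphic form. This makes $Y$ a complete, possibly branched, minimal surface with periods.

Each node corresponds to an {\it annulus} of large modulus in $M_n$. The Gauss map omits six values on this annulus, so it is almost constant there. In a suitable coordinate, $\Phi_n=c_n(\nu+o(1))z^{k-1}dz$, with $\nu$ a nonzero null vector and $k\geq0$.
\begin{itemize}
\item If $k=0$, the annulus is {\it cylindrical}. It joins cylindrical ends of components whose scales are comparable to its period.
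\item If $k\geq1$, it is {\it conical}. It {\it leaves} one component through an end of order $k$, and {\it arrives} at a point of multiplicity $k$ of a component of much larger scale.
\end{itemize}
We identify comparable scales and order the others. We insert flat cones as extra components, so that each conical annulus joins consecutive scales and the ends of $M_n$ lie on planes of a common largest scale.

\begin{proposition}\label{limit}
The conical annuli can be divided into {\rm simple} annuli, which have order one, and {\rm paired} annuli, so that the following statements hold.
\begin{enumerate}[1.]
\item Call a component $Y$ {\rm thin} if a paired annulus arrives at it. Then $Y$ is flat and has a {\rm partner} $Y'$, which is isometric to $Y$ and has the opposite normal. Away from finitely many points, they are joined in $\Omega_n$ by a layer of thickness $o(\lambda_Y)$. The annuli that leave $Y$ are paired with those that leave $Y'$.
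\item Every other component $Y$ is unbranched. If it is a plane, the annulus that leaves it is simple. If it is nonflat, it is filled by a limit of subsets of $\Omega_n/\lambda_Y$. Its free and paired ends then give simple and paired annuli, respectively.
\end{enumerate}
In particular, each paired annulus that arrives at $Y$ begins a path of paired annuli from $Y$ to $Y'$, which descends to a nonflat component and ascends again.
\end{proposition}
\begin{proof}
We use induction on the scale. Suppose that two paired annuli arrive at $Y$ and $Y'$. A thin layer between two pieces of $M_n$ can be prolonged for as long as the pieces remain close. To see this, apply the sweeping principle to a front that is sufficiently concave in the direction across the layer. At each intermediate scale the two annuli converge to the same cone, so the layer reaches $Y$ and $Y'$.

Near the arrival points, $Y$ and $Y'$ are ordered multigraphs that meet at the center. They coincide by the maximum principle. The layer therefore continues along all paths that avoid the nodes. It defines an injective local isometry, which extends to an isometry $Y\to Y'$. Its normalized thickness converges to a positive Jacobi function on a parabolic surface. Hence $Y$ is flat, and item~1 holds.

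Now suppose that all annuli arriving at $Y$ are simple, so that $Y$ is unbranched. Assume that $Y$ is nonflat, and rescale so that $\lambda_Y=1$. Cut $\Omega_n$ along a cap at each free end of each smaller nonflat component. The corners created are convex. Each simple annulus, together with the planes and caps below it, becomes a graph of small slope over a disk.

The complement of the nodes in $Y$ contains an unstable compact domain. Push this domain inward, using a positive function with zero boundary values on which the Jacobi operator is positive. The sweeping principle gives a ball of fixed radius in the cut manifold that touches the part converging to $Y$. Consider the points that can be joined to its center by paths of bounded length that stay a definite distance from the boundary. Let $y_n$ be a boundary point nearest to such a point.

A ball of definite radius touches at $y_n$. So $y_n$ does not converge to a point of a thin component, and no blow-up about $y_n$ is nonflat or bounds a collapsing layer. Nor is a blow-up a flat cylinder or torus. In that case the ball would contain closed geodesics with lengths tending to zero. These could be translated along the path up to $Y$, making $Y$ invariant under a line of translations.

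By the induction hypothesis, the boundary near $y_n$ is therefore a graph of small slope over a disk of uniform radius, and it converges to a minimal graph. Two such limit graphs cannot touch without coinciding. Thus the part of $\Omega_n$ under consideration converges to a flat domain that has $Y$ as a boundary component. Lemmas~\ref{half} and~\ref{ends} finish the proof.
\end{proof}

\begin{corollary}\label{LR}
If every cycle in $K$ has vertical flux, then a standard filled surface is a vertical catenoid.
\end{corollary}
\begin{proof}
Write $dh=s_1s_2$ and consider the data $(\mu g,dh)$ for $\mu>0$. Their periods vanish on $K$ and on the end loops. The set of $\mu$ for which they define a filled surface with the same $K$ is open by Lemma~\ref{open}. It is closed by Proposition~\ref{limit}: the kernel of the limit filling is contained in $K$ and has the same rank, so it equals $K$. Hence this set is $(0,\infty)$.

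Suppose that $g$ has a zero or pole of order $k$ at a point of $\Sigma$ where $dh$ vanishes to order $l\geq0$. As $\mu\to\infty$ or $\mu\to0$, we obtain a nonflat limit with data $(z^{\pm k},c\,z^ldz)$. Its end $z=\infty$ has order $k+l+1\geq2$, while $z=0$ is a regular point or an end of order one. This contradicts Proposition~\ref{limit} and Lemma~\ref{ends}.

Thus $dh$ has a pole wherever $g$ is $0$ or $\infty$, and it has no zeros. Therefore $\Sigma$ is a sphere, $dh$ has two simple poles, and $g$ has degree one.
\end{proof}

\section{A compactness theorem in genus one.}\label{s4}

Fix $m\geq1$. We consider standard filled surfaces of genus one with ends $p_1,\dots,p_{2m}$, where $p_{2i-1}$ and $p_{2i}$ are the lower and upper ends of a pair. We also allow one free end $p_0$, with $\Omega$ below it. If there is none, all references to $p_0$, and all conditions involving its growth $Q_0$, are to be ignored. Let $r$ be the number of points $p_j$.

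The spinor $s_1$ has simple poles at the odd ends, and $s_2$ has simple poles at the even ends. The logarithmic growths $Q_j=-\mathrm{Res}_{p_j}s_1s_2$ satisfy
\begin{equation}\label{Q}
\textstyle\sum_jQ_j=0,\qquad Q_{2i-1}\leq Q_{2i},\qquad Q_0\leq0.
\end{equation}
By Lemma~\ref{open}, $K=\Lambda\oplus\Z A$ with $A\neq0$ in $H_1(\Sigma)$. By Corollary~\ref{LR}, the flux of $A$ is not vertical. After a homothety and a rotation about the vertical axis,
\begin{equation}\label{G}
\frac1{2\pi i}\int_As_1^2=1,\qquad \frac1{2\pi i}\int_As_2^2=-1.
\end{equation}
We put $\varphi=\frac1{2\pi i}\int_As_1s_2$. This real number depends on the choice of $A$ in the coset $A+\Lambda$.

Let $\cW$ be the space of isomorphism classes of the following data: a torus with $r$ distinct marked points; a coset $A+\Lambda$ with $A\neq0$ in $H_1(\Sigma)$; and two sections $s_1,s_2$ of a spin bundle, with at most simple poles at the odd and the even points, respectively. Let $\zeta$ be the flat coordinate centered at $p_j$ with $\int_Ad\zeta=1$. Write the spinor that may have a pole at $p_j$ as
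\[
(a_j/\zeta+b_j+\cdots)\sqrt{d\zeta}.
\]
We require $a_j\neq0$ for $j\geq1$, but we allow $a_0=0$. By the Riemann--Roch theorem, $\cW$ is a complex manifold of dimension $2r$. Locally on $\cW$ we have the holomorphic map
\[
\cF=\Big((b_j)_{j\neq1,2},\ (Q_j)_{j\neq1},\ \int_As_1^2,\ \int_As_2^2,\ \varphi\Big)
\]
to $\C^{2r}$. By the residue theorem, $b_1$ and $b_2$ vanish when the other $b_j$ do.

Let $\cM\subset\cW$ be the set of points that describe the above filled surfaces, normalized by~\eqref{G}. We also include in $\cM$ the points with $a_0=b_0=0$ that describe such a surface without a free end. In that case $p_0$ is just a marked zero of $s_2$, and $Q_0=0$. Lemma~\ref{open} gives the following property.
\begin{enumerate}
\item[(O)] Let $x\in\cM$, and let $x'\in\cW$ be close to $x$. Suppose that at $x'$ all $b_j$ vanish, $\varphi$ and $Q$ are real, and~\eqref{Q}, \eqref{G} hold. If $Q_0(x)=0$, suppose also that $Q_0(x')=0$. Then $x'\in\cM$.
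\end{enumerate}

In a degenerating sequence, a {\it sheet} is a maximal connected union of planes and annuli of order one. It is a graph of small slope with {\it holes}, through which it is attached to smaller components. Since a plane has one end, a sheet has one {\it exit}, which is either an end of $M_n$ or a point of a larger component.

\begin{proposition}\label{compact}
Let $x_n\in\cM$ and $Q(x_n)\to Q\neq0$. Then a subsequence satisfies one of the following.
\begin{enumerate}[(a)]
\item It converges in $\cM$.
\item The data converge, except that $p_0$ tends to an odd end $p_j$. In this case $a_0\to0$ and $Q_0+Q_j=0$.
\item It is a {\rm chain}. This means that $2m$ vertical catenoids, of a common scale tending to infinity, are joined cyclically by $2m$ sheets with exits $p_1,\dots,p_{2m}$. The catenoids have alternately paired and free ends. The point $p_0$ lies on an odd sheet, or is joined to one by a catenoid of bounded scale. There are no other nonflat components.
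\end{enumerate}
\end{proposition}
\begin{proof}
Apply Proposition~\ref{limit}. The dual graph of the nodal curve is either a tree with one vertex of genus one, or has exactly one cycle, which we call the {\it ring}. We call this vertex or this ring the {\it core}. An annulus outside the core is homologous to a sum of distinct end loops. So it has no period, and its flux is vertical and bounded. No component is an unbranched flat torus, because the periods of $M_n$ are parallel. We say that the ring is {\it closed} if it passes through no free end of a nonflat component.

\begin{assertion}\label{a1}
Two partners either both lie on a closed ring, or are horizontal planes.
\end{assertion}
\begin{proof}
We use downward induction on the scale. Partners are isometric, so they have genus zero. Suppose that $Y,Y'$ are not both on a closed ring. Then they have no cylindrical ends, since a cylindrical annulus has a period and so lies on a closed ring.

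Consider the partners reached by leaving $Y$ and $Y'$. They are joined by a path through $Y$ and $Y'$, so they are not both on a closed ring either. By induction they are horizontal planes. Hence $Y$ is horizontal, and $X|_Y$ is a rational function with simple poles. If its degree exceeded one, it would have two distinct branch points. These would begin two paths of paired annuli from $Y$ to $Y'$, which would form a closed ring.
\end{proof}

So a nonflat component that is not on a closed ring has ends of order one, and its paired ends are horizontal. If its end loops have no periods and vertical flux, then it is standard, because free ends have nonzero charge.

\begin{assertion}\label{a2}
Suppose that a sheet exits at an end of $M_n$. Suppose that its holes have no periods and vertical flux, and that they are free ends, except for at most one paired end of a catenoid. Then the sheet has only one hole.
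\end{assertion}
\begin{proof}
We may assume that $g$ is small on the sheet. Then $w=\int s_2^2$ is a global coordinate on it, with $dh=g\,dw$ and $s_1^2=g^2dw$. Let the holes have centers $w_i$ and charges $c_i$. Each $|c_i|$ is comparable to the scale of the attached component, and $|w_i-w_j|\gg|c_i|+|c_j|$.

By Cauchy's formula, $g=\sum g_i$, where $g_i$ is holomorphic outside the $i$-th hole and
\[
g_i=-\frac{c_i}{w-w_i}+O\left(\frac{c_i^2}{|w-w_i|^2}\right).
\]
For $j\neq i$, integration around the $i$-th hole gives
\[
f_{ij}:=\frac1{2\pi i}\oint g_ig_j\,dw=-f_{ji}=\frac{c_ic_j}{w_i-w_j}(1+o(1)).
\]
As $\oint s_1^2=0$ around each hole, we have $\sum_jf_{ij}=0$ for each $i$. Multiplying by $w_i$ and summing, we obtain
\begin{equation}\label{vir}
\sum_{i<j}c_ic_j(1+o(1))=0.
\end{equation}

If all holes are free ends, all charges are positive, and so there is only one hole. Otherwise there is one charge $-c<0$. Suppose that there are also $k\geq1$ positive charges, with sum $S$. Then~\eqref{vir} gives $2c\leq(1-\frac1k+o(1))S$. The partner sheet has one hole of charge $-c(1+o(1))$, and its other holes are free ends. The two exits are paired ends of $M_n$, so their total charge is nonpositive. Hence $2c\geq(1+o(1))S$, a contradiction.
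\end{proof}

\begin{assertion}\label{a3}
Every nonflat component $Z$ outside the core is a vertical catenoid of bounded scale. If its ends are free, one of them leads to $p_0$; we then call $Z$ the {\rm leaf}. If they are paired, one of them is the only paired hole of a sheet that also has a free hole on the ring.
\end{assertion}
\begin{proof}
The first statement follows from Corollary~\ref{LR} and the bound on the fluxes. No annulus arrives at $Z$. Indeed, such an annulus would be simple and not horizontal. It would lead down to a free end whose horizontal flux is nonzero and tends to zero. This is impossible for a cycle in $K$, by~\eqref{G}.

So one end of $Z$ leads toward the core and the other leads away from it. Consider the sheet of the latter end. Its holes are ends of catenoids. At most one of them is paired, since two would create a cycle. It exits at an end of $M_n$, because a vertical catenoid has no vertical normals. By Assertion~\ref{a2}, $Z$ is its only hole.

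If this hole is free, the loop around the exit bounds, and the exit is $p_0$ by Lemma~\ref{open}. If it is paired, the partner sheet has no other paired hole. That sheet must have further holes, since it leads to the core. By Assertion~\ref{a2}, one of them lies on the ring.
\end{proof}

We now distinguish three cases.

\medskip\noindent
(E1) {\sc The core is a component $Z$ of genus one.}

This component is nonflat and standard. The only other possible nonflat component is the leaf. So each end of $Z$ leads to one end of $M_n$. Paired ends lead to paired ends, and a free end leads to $p_0$. Cycles that bound in the filling of $Z$ also bound in $\Omega_n$. By Lemma~\ref{open}, $Z$ and $M_n$ therefore have the same cycle $A$. Corollary~\ref{LR} and~\eqref{G} show that $\lambda_Z$ is comparable to one.

Hence (a) holds, unless $p_0$ tends to another end $p_j$. In that event $a_0\to0$, and $j$ is odd because the normal of the sheet in question points upward. Since $b_0=0$, the limit of $s_2$ vanishes at $p_j$. So the limit of $s_1s_2$ has no residue there. This says that $Q_0+Q_j=0$, and (b) holds.

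\medskip\noindent
(E2) {\sc The core is a closed ring.}

We show that this case does not occur. Every conical annulus of the ring is paired, since a simple one would lead down the ring to a free end. We claim that the components of the ring have bounded scales, and that the scales of the nonflat ones tend to zero.

Suppose first that all annuli of the ring are cylindrical. Let $\lambda$ be their common scale and $C$ their class in $H_1(\Sigma_n)$. Since $C$ has a period, $A\cdot C\neq0$. Hence $\tau=\int_Ad\zeta\big/\int_Cd\zeta$ tends to infinity. The horizontal part $\omega$ of $\Phi_n$ has no residues, and integration along the cylinders gives
\[
\int_A\omega=\tau\Big(\int_C\omega+o(\lambda)\Big).
\]
The horizontal part of a nonzero null vector is nonzero, so $|\int_C\omega|$ is comparable to $\lambda$. By~\eqref{G}, $\lambda\to0$.

Otherwise, let $Y$ be a component of the ring of largest scale. All annuli of the ring have the same period, so cylindrical ones can occur only at its smallest scale. Thus two paired annuli of the ring arrive at $Y$, at points $q_1,q_2$. They begin two paths to $Y'$, through nonflat components $Z_1,Z_2$. Since the graph has only one cycle, these paths make up the ring, and $Y$ has no branch points other than possibly $q_1,q_2$. By Assertion~\ref{a1}, applied above $Y$, the component $Y$ is horizontal. Also $X(q_1)\neq X(q_2)$, because a rational function whose critical values lie in $\{0,\infty\}$ has only one zero.

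Join $Z_1$ to $Z_2$ by an arc through $Y$, and return along the other side of the layer. By Lemma~\ref{half}, we can close up these arcs inside $Z_1$ and $Z_2$ to get a cycle that bounds in $\Omega_n$. It goes once around the ring, so it is $\pm A$ modulo $\Lambda$. The normals on the two sides of the layer are opposite. The horizontal flux of this cycle therefore has length
\[
\lambda_Y\big(2|X(q_1)-X(q_2)|+o(1)\big).
\]
So $\lambda_Y$ is bounded, which proves the claim.

It follows that the flux of each annulus attached to the ring tends to zero. By Assertion~\ref{a3}, each branch attached to the ring contains at most one of $p_1,\dots,p_{2m}$. If it also contains the leaf, that end is odd. Thus all entries of $Q$ vanish, except perhaps $Q_0$ and one entry $Q_j=-Q_0\geq0$ with $j$ odd. As $Q_j\leq Q_{j+1}=0$, we get $Q=0$, a contradiction.

\medskip\noindent
(E3) {\sc The core is a ring that passes through a free end.}

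The annuli of the ring are now homologous to $\pm A$ modulo end loops. They have no periods, and their horizontal flux is fixed by~\eqref{G}. Let $Z$ be a nonflat component of the ring of largest scale $\lambda$. Then $\lambda$ is bounded below, so no nonflat component has a much larger scale.

If the ring leaves $Z$ through an end, the sheet of that end exits at an end of $M_n$, and so is horizontal. If it does not, the flux of the ring is $o(\lambda)$. In both cases all fluxes of $Z$ are vertical. Hence $Z$ is a catenoid and $\lambda\to\infty$.

The annuli outside the ring have bounded flux. So the ring passes through both ends of $Z$, and its flux is comparable to $\lambda$. All its nonflat components then have scale $\lambda$, and they are catenoids by the same argument. On each sheet of the ring, the two large charges have opposite signs, so one hole is free and the other is paired. By Assertion~\ref{a3}, the only other possible nonflat component is the leaf. Hence (c) holds.
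\end{proof}

\section{Surfaces close to a chain of catenoids.}\label{s5}

\begin{definition}
A point $x\in\cM$ is {\it symmetric} if $\Sigma$ has an anticonformal involution with the following properties. It pulls back $s_1^2$, $s_2^2$ and $s_1s_2$ to their conjugates, and sends $A$ to $-A$. Its fixed set consists of two circles. One contains $p_2,p_4,\dots,p_{2m}$. The other, $\Gamma$, contains the remaining marked points and can be oriented so that $A\cdot\Gamma=1$.

The {\it type} of $x$ is the cyclic order of the marked points on $\Gamma$. We call $x$ {\it regular} if it is symmetric and $d\cF_x$ is invertible.
\end{definition}

On symmetric points we make $\varphi$ single valued, as follows. Each generator of $\Lambda$ surrounds exactly one marked point of $\Gamma$. So there is a unique $A$ in its coset whose intersection number is one with the arc of $\Gamma$ that ends at $p_1$, and zero with the other arcs between marked points. We use this $A$.

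Conjugating all data and reversing $A$ defines an involution of $\cW$. It preserves the equations $b_j=0$ and~\eqref{G}, and conjugates $Q$ and $\varphi$. Among its fixed points in $\cM$, the symmetric points of a given type form an open and closed set. Near a regular point, the injectivity of $\cF$ forces all points of $\cM$ to be fixed. Hence {\it the symmetric points form a closed subset of $\cM$, and the regular points form an open subset.}

\begin{proposition}\label{chain}
Let $x_n$ be a chain. Then $x_n$ is regular for large $n$, and $|\varphi(x_n)|\to\infty$. Suppose also that $Q_0+Q_j<0$ at $x_n$ for all odd $j$. If $x_n'$ is a chain with the same $Q$, $\varphi$ and type as $x_n$, then $x_n'=x_n$ for large $n$.
\end{proposition}
\begin{proof}
Renumber the pairs so that the sheets occur in the order $p_1,\dots,p_{2m}$ as we go up the catenoids. Write $\Sigma_n=\C^*/q^{\Z}$, with the waists of the catenoids going around the origin. Let $z_k$, $k\in\Z$, be the consecutive lifts of these ends, so that $z_{k+2m}=qz_k$ and $z_k/z_{k+1}\to0$. Let $C_k$ be a circle in the catenoid between $z_k$ and $z_{k+1}$. Rescale so that $\frac1{2\pi i}\int_{C_0}s_1s_2=1$. The growths and the horizontal fluxes then tend to zero.

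Assume first that there is no point $p_0$. In this proof, $a_k$ denotes the polar coefficient in the coordinate $z$. The spinor with a pole at $z_k$ has no zero and no other pole on the sheet of $z_k$ and the two adjacent catenoids. As the sheet is asymptotically a plane, this spinor equals $(1+o(1))a_k\sqrt{dz}/(z-z_k)$ there. In particular, the spinors are single valued with respect to $\sqrt{dz}$. Periodicity and Cauchy's formula give
\[
s_1=\sum_{k\ \rm odd}\frac{a_k\sqrt{dz}}{z-z_k},\qquad
s_2=\sum_{k\ \rm even}\frac{a_k\sqrt{dz}}{z-z_k}.
\]

Introduce the $2m$-periodic variables
\[
F_k=-\frac{a_ka_{k+1}}{z_{k+1}},\qquad \beta_k=-\frac{z_k}{a_k^2}.
\]
They are local coordinates on $\cW$ and determine the point. For $k<l$ they satisfy
\begin{equation}\label{id}
\frac{z_k}{z_{k+1}}=F_k^2\beta_k\beta_{k+1},\qquad
\frac{a_ka_l}{z_k-z_l}=\frac{F_k\beta_{k+1}F_{k+1}\cdots\beta_{l-1}F_{l-1}}{1-z_k/z_l}.
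\end{equation}
On the $k$-th catenoid $s_1s_2\sim F_k\,dz/z$, and the waist lies at $|z/z_{k+1}|\sim|F_k\beta_{k+1}|$. Therefore $F_k\to1$ and $\beta_k\to0$.

Let $s$ be the spinor that is regular at $z_k$. Computing residues and using~\eqref{id}, we find
\begin{equation}\label{per}
\frac1{2\pi i}\int_{C_k}s_1s_2=F_k+O(|\beta|^2),\qquad
\frac1{2\pi i}\int_{C_k}s^2=2F_{k-1}\beta_kF_k+O(|\beta|^3).
\end{equation}
The right-hand sides are convergent power series with real coefficients near $(F,\beta)=(1,0)$, and they define a local biholomorphism there. Prescribing these $4m$ periods is equivalent to prescribing the residues of $s_1^2,s_2^2,s_1s_2$ and their integrals over $A$. This proves that $d\cF$ is invertible at $x_n$. It also proves uniqueness, once the order of the sheets, $Q$ and $\varphi$ are given.

The prescribed periods are real, so $F$ and $\beta$ are real. By~\eqref{G}, the $\beta_k$ alternate in sign, and then so do the $z_k$, by~\eqref{id}, if we take $z_1=1$. The involution $z\mapsto\bar z$ shows that $x_n$ is symmetric. Its type and the sign of $\varphi$ determine the order of the sheets. Since $C_0\in K$, we have $|\varphi(x_n)|\to\infty$ in the original normalization.

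Now suppose that $p_0$ is present, on the sheet of $z_j$ with $j$ odd or on its leaf. Let $z_*=\xi z_j$ be its lift. Then $s_2$ has an extra term $a_*\sqrt{dz}/(z-z_*)$, together with its periodic copies.

We have $\xi\to1$. Indeed, $s_1s_2\sim dz/z$ away from the poles, and so $s_2\sim(z-z_j)\sqrt{dz}/(a_jz)$ there. If $\xi$ stayed away from $1$, the mean value of $s_2/\sqrt{dz}$ on a small circle about $z_*$ would not vanish. This contradicts $b_0=0$.

Write
\[
a_*=\eta\,(z_*-z_j)/a_j=-\eta(\xi-1)\beta_ja_j.
\]
The residue of $s_1s_2$ at $z_*$ is $\eta(1+o(1))$, so $\eta\to0$. By~\eqref{id}, the new terms in~\eqref{per} are real power series divisible by $\eta(\xi-1)\beta_j$. There are two new equations, namely the residue condition and $b_0=0$:
\[
-Q_0=\eta\,(1+O(|\beta|)),\qquad 0=F_j-F_{j-1}/\xi+O(|\beta|).
\]
The enlarged system is again invertible at $(F,\beta,\xi,\eta)=(1,0,1,0)$. The previous conclusions follow for each choice of $j$, and $p_0$ lies on $\Gamma$ next to $p_j$.

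It remains to recover $j$ from the type. Adding the residues of $s_1s_2$ at $z_j$ and $z_*$, and using $b_0=0$, we get
\[
Q_0+Q_j=(\xi-1)(1+o(1)).
\]
Under the additional hypothesis, $\xi<1$. Hence $p_j$ is the marked point that follows $p_0$ in the direction of increasing $|z|$.
\end{proof}

\section{The proof of Theorem~\ref{main}.}\label{s6}

\begin{lemma}\label{isol}
Every $x\in\cM$ with $Q(x)\neq0$ is an isolated point of its fiber of $\cF$.
\end{lemma}
\begin{proof}
Fix $Q\neq0$, and suppose that the set $\mathcal Y$ of nonisolated points of $\cM$ with growths $Q$ is nonempty. It is closed in $\cM$. By (O), it contains a complex analytic curve through each of its points. By Proposition~\ref{chain}, no sequence in $\mathcal Y$ is a chain.

Let $f_1,f_2,\dots$ be the following finite list of holomorphic functions: the constant $1$, the invariants $g_2,g_3$ of the lattice of $d\zeta$, the values $\wp(p_j-p_2)$ for $j\neq2$, and the $a_j^2$. They cannot all be constant on a curve in $\mathcal Y$. If there is a free end, multiply all of them by $a_0^2$.

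We claim that $\sum|f_i|^2$ attains a positive maximum. This is clear from Proposition~\ref{compact} if case (b) does not occur. If there is a free end, the sum tends to zero in case (b), so the claim again holds. If $p_0$ is only a marked zero of $s_2$, we forget it, which is a finite-to-one operation, and argue without it. At a maximum, every $f_i$ is constant on the curve through that point. This is a contradiction.
\end{proof}

\begin{theorem}\label{sym}
Let $x\in\cM$. Suppose that $Q(x)\neq0$ and that $Q_0+Q_j\leq0$ for every odd $j$. Then $x$ is symmetric.
\end{theorem}
\begin{proof}
Put $Q_0^*=0$ and $Q_j^*=(-1)^j$ for $j\geq1$. For $t\in[0,1]$, let $\cM_t$ be the set of points of $\cM$ with growths $(1-t)Q^*+tQ(x)$. These growths are nonzero and satisfy~\eqref{Q}. For $t<1$ they satisfy $Q_0+Q_j<0$ for all odd $j$. On $\cM_0$ every cycle in $\Lambda$ has zero flux, so $\varphi$ is single valued on all of $\cM_0$.

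We first make an observation. Suppose that $t<1$ and that all points of $\cM_t$ are regular. Then $\varphi\colon\cM_t\to\R$ is a local homeomorphism, by (O). It is proper by Propositions~\ref{compact} and~\ref{chain}. So $\cM_t$ is a union of lines, each mapped homeomorphically onto $\R$ and each of constant type. By Proposition~\ref{chain}, different lines have different types. Therefore {\it a point of $\cM_t$ is determined by its type and by $\varphi$.} The same holds for $\cM_0\cap\{\varphi>c\}$, if all points of that set are regular.

Suppose that for some $t_1<1$ there are nonregular points in the sets $\cM_t$, $t\leq t_1$. By Propositions~\ref{compact} and~\ref{chain}, these points form a compact set. Choose one, $y\in\cM_t$, with $t$ least. If $t=0$, choose it with $\varphi$ greatest.

By Lemma~\ref{isol}, $\cF$ is a branched covering near $y$, of some degree $d\geq1$. Take values tending to $\cF(y)$, obtained by decreasing $t$ if $t>0$, and by increasing $\varphi$ if $t=0$. By (O), their preimages near $y$ lie in $\cM$. They are regular by the choice of $y$, so each value has $d$ distinct preimages near $y$.

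Thus $y$ is a limit of symmetric points, and so is symmetric. The $d$ preimages then have the type of $y$ and a common value of $\varphi$. By the observation, $d=1$. Hence $y$ is regular, a contradiction.

So all points of $\cM_t$ are symmetric for $t<1$. By Lemma~\ref{isol}, $\cF$ is open at $x$. By (O), $x$ is a limit of such points, and therefore it is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ be as in the statement, with $r$ ends. After a rotation, its ends are horizontal planar or catenoidal ends, ordered by height. Their growths are nondecreasing in this order. They are not all zero, by the halfspace theorem~\cite{hm}. Also $r\geq3$, by~\cite{sc}.

If $r=2m$, label the ends $p_1,\dots,p_{2m}$ from the bottom. If $r=2m+1$, label them $p_0,\dots,p_{2m}$. In the latter case we may assume, after reflecting in a horizontal plane, that $Q_0+Q_{2m}\leq0$. Then $Q_0+Q_j\leq0$ for all $j$.

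Let $\Omega$ be the closure of the component of $\R^3-M$ that contains the region between the ends $p_1$ and $p_2$. After normalization, $M=\partial\Omega$ defines a point of $\cM$, which is symmetric by Theorem~\ref{sym}. The involution has fixed points, so it is the restriction of the reflection in a vertical plane $P$.

The two fixed circles, with the ends removed, form a family of disjoint proper arcs in $P$. On a large circle of $P$, each end $p_j$ gives two endpoints of these arcs, $L_j$ on the left and $R_j$ on the right. Their cyclic order is
\[
\dots,\ L_{2m-1},\ L_{2m},\ R_{2m},\ R_{2m-1},\ \dots
\]
Since the arcs are disjoint, each has an even number of these points on either side. So no arc joins two points $L_j$ of even index, or two points $R_j$ of even index.

The $m$ arcs of the fixed circle through $p_2,\dots,p_{2m}$ therefore run from left to right. Being disjoint, they preserve the order of heights, so each joins $L_j$ to $R_j$ for some $j$. The closure in $\Sigma$ of one such arc is then the whole circle, and hence $m=1$. Thus $r=3$, and the last statement of the theorem follows from Costa's classification~\cite{co}.
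\end{proof}

\begin{thebibliography}{99}
\bibitem{cm} T. H. Colding and W. P. Minicozzi II, The Calabi--Yau conjectures for embedded surfaces, {\it Ann. of Math.} 167 (2008).
\bibitem{col} P. Collin, Topologie et courbure des surfaces minimales proprement plong\'ees de $\R^3$, {\it Ann. of Math.} 145 (1997).
\bibitem{cr} C. Cos\'\i n and A. Ros, A Plateau problem at infinity for properly immersed minimal surfaces with finite total curvature, {\it Indiana Univ. Math. J.} 50 (2001).
\bibitem{co} C. J. Costa, Classification of complete minimal surfaces in $\R^3$ with total curvature $12\pi$, {\it Invent. Math.} 105 (1991).
\bibitem{eg} A. Eremenko and A. Gabrielov, An elementary proof of the B. and M. Shapiro conjecture for rational functions, in {\it Notions of Positivity and the Geometry of Polynomials}, Birkh\"auser, 2011.
\bibitem{fs} D. Fischer-Colbrie and R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature, {\it Comm. Pure Appl. Math.} 33 (1980).
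\bibitem{hk} D. Hoffman and H. Karcher, Complete embedded minimal surfaces of finite total curvature, in {\it Geometry V}, Encyclopaedia Math. Sci. 90, Springer, 1997.
\bibitem{hm} D. Hoffman and W. H. Meeks III, The strong halfspace theorem for minimal surfaces, {\it Invent. Math.} 101 (1990).
\bibitem{lro} R. Langevin and H. Rosenberg, A maximum principle at infinity for minimal surfaces and applications, {\it Duke Math. J.} 57 (1988).
\bibitem{lr} F. J. L\'opez and A. Ros, On embedded complete minimal surfaces of genus zero, {\it J. Differential Geom.} 33 (1991).
\bibitem{mprR} W. H. Meeks III, J. P\'erez and A. Ros, Uniqueness of the Riemann minimal examples, {\it Invent. Math.} 133 (1998).
\bibitem{mprS} W. H. Meeks III, J. P\'erez and A. Ros, Structure theorems for singular minimal laminations, arXiv:1602.03197.
\bibitem{mprB} W. H. Meeks III, J. P\'erez and A. Ros, Bounds on the topology and index of minimal surfaces, {\it Acta Math.} 223 (2019).
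\bibitem{pr} J. P\'erez and A. Ros, Some uniqueness and nonexistence theorems for embedded minimal surfaces, {\it Math. Ann.} 295 (1993).
\bibitem{ros} A. Ros, Compactness of spaces of properly embedded minimal surfaces with finite total curvature, {\it Indiana Univ. Math. J.} 44 (1995).
\bibitem{sc} R. Schoen, Uniqueness, symmetry, and embeddedness of minimal surfaces, {\it J. Differential Geom.} 18 (1983).
\bibitem{tr} M. Traizet, An embedded minimal surface with no symmetries, {\it J. Differential Geom.} 60 (2002).
\end{thebibliography}
\end{document}
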